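\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm,enumerate}
\usepackage{hyperref}
\renewcommand{\vec}{\bm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Exp}{\mathbb E}
\newcommand{\sd}{\mathrm d}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\mv}{\mathrm{mv}}
\newcommand{\ev}{\mathrm{ev}}

\title[Quantum optimality of the conjugate gradient and Lanczos algorithms]{Optimality of the conjugate gradient and Lanczos algorithms among quantum matrix--vector algorithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
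We determine the quantum query complexity of solving a real linear system whose matrix can be applied to vectors in superposition. For a positive definite $N\times N$ system with condition number $\kappa$ and tolerance $\epsilon$ it is of order $\min\{N,\sqrt\kappa\log(1/\epsilon)\}$, the cost of the conjugate gradient algorithm. For queries to the quadratic form, and $N$ large enough, the leading constants agree as well. We obtain matching bounds for indefinite systems and for the largest eigenvalue. The proofs rest on an exact formula: if one eigenvalue is deleted from a fixed list and the eigenvectors are drawn at random, then the acceptance probability of a $t$-query algorithm is a polynomial of degree $O(t)$ in the deleted eigenvalue.
\end{abstract}

\maketitle

\section{Introduction}

The conjugate gradient algorithm (CGA) \cite{HS52} solves a positive definite system $W\vec x=\vec b$ using the $N\times N$ matrix $W$ only through its products with vectors. If the spectrum of $W$ lies in $[1,\kappa]$, the $k$th iterate satisfies
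\begin{equation}\label{eq:cg}
\|\vec x-\vec x_k\|_W\le 2e^{-k\theta(\kappa)}\|\vec x\|_W,\qquad \theta(\kappa):=\log\frac{\sqrt\kappa+1}{\sqrt\kappa-1},
\end{equation}
and $\vec x_N=\vec x$. A tolerance $\epsilon$ therefore costs $O(\min\{N,\sqrt\kappa\log(1/\epsilon)\})$ products.

It is natural to ask whether any other use of these products can do better. For deterministic algorithms the negative answer is classical \cite{NY83}. For randomized algorithms it came much later. Braverman, Hazan, Simchowitz and Woodworth \cite{BHSW20} used Wishart matrices to obtain $\sqrt\kappa$ up to logarithms. Derezi\'nski, Epperly and Meyer \cite{DEM26}, building on \cite{CDLLN24}, obtained $\sqrt\kappa\log(1/\epsilon)$ in high dimension, and $\kappa\log(1/\epsilon)$ for indefinite systems; see also \cite{Sha26}. For the largest eigenvalue, see \cite{SER18,BHSW20}. Arguments of this kind follow the list of vectors that the algorithm has queried.

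A quantum algorithm has no such list, and its queries are demonstrably stronger. A single evaluation of a function in superposition yields its whole gradient \cite{Jor05}. Three lines of work bear on whether this extra strength helps with $W\vec x=\vec b$.

First, Garg, Kothari, Netrapalli and Sherif \cite{GKNS21} showed that quantum algorithms cannot improve on accelerated methods for smooth convex minimization in high dimension, apart from logarithmic factors. Their functions are built to hide directions from a local query. A quadratic cannot do this, since every exact product depends on all of $W$. Second, Childs, Hung and Li \cite{CHL21} proved quantum lower bounds for matrix--vector queries over finite fields, where there is no condition number. Third, Childs \cite{Chi26} recently proved lower bounds over the reals, in terms of the dimension, for the trace, the determinant, matrix inversion and convex optimization. This is the work closest to ours. To our knowledge it has remained open whether quantum queries can improve the dependence on $\kappa$ and $\epsilon$ in \eqref{eq:cg}. We show that they cannot.

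Our approach has a parallel in average-case analysis. Paquette and Trogdon \cite{PT20} study the CGA and MINRES on random matrices by passing to the spectral measure of the pair $(W,\vec b)$. In the invariant case its weights are normalized chi-squared variables, and the errors are expressed through its orthogonal polynomials at the origin. The performance of a Krylov method is thereby read off from a polynomial in one variable, evaluated just outside the spectrum. We show that on a suitable invariant ensemble the same is true of \emph{every} quantum algorithm, although it builds no Krylov space.

This article makes three contributions.
\begin{itemize}
\item We prove that the acceptance probability of a quantum algorithm, averaged over Haar eigenvectors, is a polynomial in the position of a missing eigenvalue.
\item We use this to find the quantum complexity of definite and indefinite linear systems and of the largest eigenvalue, up to absolute constants and in every dimension.
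\item We deduce quantum lower bounds for smooth convex minimization that lose no logarithms, and a nearly tight bound for zero-sum games.
\end{itemize}

Several ingredients are borrowed. The polynomial method is from \cite{BBCMW01}, and its combination with the growth of Chebyshev polynomials is from \cite{BCWZ99}. That few matrix--vector queries involve only Fourier modes of low rank, and can be defeated by a witness orthogonal to those modes, comes from \cite{CHL21,Chi26}. Turning a linear solver into an eigenvalue test follows \cite{BHSW20}. The exchange of eigenvalues for missing eigenvalues is a relative of the particle--hole duality in \cite{Bor02}.

The rest of this section defines the model and states the results. Section~\ref{sec:rank} introduces the rank of a procedure. Section~\ref{sec:OPs} collects estimates for orthogonal polynomials. Section~\ref{sec:hole} proves the exact formula, and Section~\ref{sec:analysis} completes the proofs.

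\subsection{Notation}

Vectors are in boldface, $\vec f_1$ is the first standard basis vector, $\|\cdot\|$ is the Euclidean or operator norm, and $\|\vec y\|_W^2=\vec y^TW\vec y$. The real symmetric $N\times N$ matrices form the space $\Sym_N$. The symbols $\asymp$, $O(\cdot)$ and $\Omega(\cdot)$ hide absolute constants only. The Chebyshev polynomials of the first kind are $T_m$.

We identify $\C^n$ with $\R^{2n}$. A Hermitian matrix $H$ then acts as a matrix $\iota(H)\in\Sym_{2n}$ with the same eigenvalues, each doubled, and $\vec x^T\iota(H)\vec x=\vec x^*H\vec x$. For a multiset $X$ of $n$ real numbers we write
\[
H_X=U\operatorname{diag}(X)\,U^*,\qquad U\text{ Haar distributed on }\mathrm U(n).
\]
The multiset $X\setminus y$ is $X$ with one copy of $y$ deleted.

\subsection{Quantum queries}

The \emph{matrix--vector query} and the \emph{evaluation query} to $W\in\Sym_N$ are the unitary operators
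\[
|\vec x,\vec y\rangle\mapsto|\vec x,\vec y+W\vec x\rangle\ \text{ on }L^2(\R^{2N}),\qquad
|\vec x,y\rangle\mapsto|\vec x,y+\vec x^TW\vec x\rangle\ \text{ on }L^2(\R^{N+1}).
\]
A $t$-query algorithm acts on a separable Hilbert space. It starts from a fixed state, alternates $t$ queries with arbitrary unitary operators that do not depend on $W$, and ends with an arbitrary measurement. Inverse and controlled queries are allowed. There is no limit on memory, precision or computation, and the output is classical. This differs from the setting of \cite{HHL09}, where the matrix is accessed through its entries and the output is a quantum state.

\subsection{The problems}

Let $E_1(\kappa)=[1,\kappa]$ and $E_2(\kappa)=[-\kappa,-1]\cup[1,\kappa]$. For $d\in\{1,2\}$, a \emph{$(d,\kappa,\epsilon)$-solver} returns $\hat{\vec x}\in\R^N$ with
\begin{equation}\label{eq:crit}
\|\hat{\vec x}-W^{-1}\vec f_1\|\le\epsilon
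\end{equation}
whenever the spectrum of $W$ lies in $E_d(\kappa)$. Any known unit vector $\vec b$ can be rotated to $\vec f_1$. Let $Q_d^{\mv}(N,\kappa,\epsilon)$ and $Q_d^{\ev}(N,\kappa,\epsilon)$ be the least numbers of matrix--vector and of evaluation queries with which this can be done, for each such $W$, with probability at least $2/3$.

Criterion \eqref{eq:crit} is implied by a relative error $\epsilon$, by a relative residual $\epsilon$ and, when $d=1$, by a relative error $\epsilon$ in the $W$-norm. Our upper bounds meet all of these stronger criteria, so the theorems hold for each of them.

\subsection{Main results}

We begin with the exact formula.

\begin{theorem}[Missing eigenvalue formula]\label{t:hole}
Let $X$ be a multiset of $n+1$ real numbers. Consider an algorithm on $\Sym_{2n}$ that makes $t$ matrix--vector queries and then accepts or rejects. There is a real polynomial $p$ of degree at most $4t$ such that
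\[
\mathbb P\big(\text{the algorithm accepts }\iota(H_{X\setminus y})\big)=p(y)\qquad\text{for all }y\in X.
\]
For evaluation queries the degree is at most $2t$.
\end{theorem}

In the next two theorems $\epsilon_0>0$ is an absolute constant.

\begin{theorem}[Positive definite systems]\label{t:pd}
Let $N\ge1$, $\kappa\ge2$ and $0<\epsilon\le\epsilon_0$. Put $L=\log(1/\epsilon)$.
\begin{enumerate}[(a)]
\item $Q_1^{\mv}(N,\kappa,\epsilon)\asymp Q_1^{\ev}(N,\kappa,\epsilon)\asymp\min\{N,\sqrt\kappa\,L\}$.
\item Let $k_*=L/\theta(\kappa)$. If $N\ge4k_*+4$, then
\[
Q_1^{\ev}(N,\kappa,\epsilon)=\Big(1+O\Big(\frac{\log L}{L}\Big)\Big)k_*,\qquad
Q_1^{\mv}(N,\kappa,\epsilon)\ge\Big(\frac12-O\Big(\frac{\log L}{L}\Big)\Big)k_*.
\]
\end{enumerate}
\end{theorem}

To leading order, $k_*$ is the iteration count given by \eqref{eq:cg}.

\begin{theorem}[Indefinite systems]\label{t:indef}
For $N\ge1$, $\kappa\ge2$ and $0<\epsilon\le\epsilon_0$,
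\[
Q_2^{\mv}(N,\kappa,\epsilon)\asymp Q_2^{\ev}(N,\kappa,\epsilon)\asymp\min\{N,\kappa\log(1/\epsilon)\}.
\]
\end{theorem}

\begin{theorem}[The largest eigenvalue]\label{t:eig}
Let $N\ge2$ and $0<\epsilon\le1/5$. Suppose the spectrum of $W\in\Sym_N$ lies in $[0,1]$. The number of queries, of either type, needed to find the largest eigenvalue within $\epsilon$ with probability $2/3$ is
\[
\asymp\min\{N,\epsilon^{-1/2}\log N\}.
\]
\end{theorem}

This is the cost of the Lanczos iteration with a random start \cite{KW92}. In the two corollaries, algorithms are again required to succeed with probability $2/3$.

\begin{corollary}[Convex minimization]\label{c:convex}
Consider quantum algorithms that query the value and the gradient of a convex function $F:\R^N\to\R$ with $\beta$-Lipschitz gradient. The following bounds hold already for quadratic $F$.
\begin{enumerate}[(a)]
\item If $F$ is $(\beta/\kappa)$-strongly convex, $\kappa\ge2$ and $\epsilon\le\epsilon_0$, then achieving $F(\hat{\vec x})-\min F\le\epsilon^2(F(0)-\min F)$ takes $\Omega(\min\{N,\sqrt\kappa\log(1/\epsilon)\})$ queries.
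\item If $F$ has a minimizer of norm at most $D$ and $\delta\le\epsilon_0^2\beta D^2/4$, then achieving $F(\hat{\vec x})-\min F\le\delta$ takes $\Omega(\min\{N,\sqrt{\beta D^2/\delta}\})$ queries.
\end{enumerate}
\end{corollary}

Thus Nesterov's accelerated method \cite{Nes18} is optimal among quantum algorithms, up to a constant factor, whenever its iteration count does not exceed the dimension.

\begin{corollary}[Zero-sum games]\label{c:games}
For all small $\delta>0$ there is an $N\asymp\delta^{-2/3}\log^{-1/3}(1/\delta)$ with the following property. Finding mixed strategies with duality gap at most $\delta$, for a payoff matrix $A\in[-1,1]^{2N\times2N}$, takes $\Omega(N)$ quantum matrix--vector queries to $A$ and $A^T$.
\end{corollary}

The exponent $2/3$ is attained by a deterministic algorithm \cite{KOS26}. It was known to be optimal for deterministic \cite{KS25} and for randomized \cite{WF26} algorithms.

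The proof for linear systems can be summarized briefly. Take for $X$ a Chebyshev grid in $[1,\kappa]$ together with $0$ and a point $\eta$ of order $\epsilon^2$. A solver, with a few extra products, can tell whether $0$ or $\eta$ is the missing eigenvalue. So the polynomial $p$ changes by a constant between $0$ and $\eta$. On the grid it is a probability, and hence bounded by one. A polynomial with both properties has degree at least about $\log(1/\eta)/\theta(\kappa)$.

\begin{remark}
When a grid point is missing, the solver may be handed a matrix that violates its promise. This causes no difficulty. The queries are unitary for every $W\in\Sym_N$, and all we use there is $0\le p\le1$.
\end{remark}

\begin{remark}
The bounds stated up to constants also hold for oracles that return finitely many digits; see Remark~\ref{r:digits}. The lower bound in Theorem~\ref{t:indef} applies a fortiori to nonsymmetric systems with queries to $W$ and $W^T$.
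\end{remark}

\begin{remark}
For matrix--vector queries, Theorem~\ref{t:pd}(b) leaves a factor of two in the leading constant. We do not know whether that factor can be gained by a quantum algorithm.
\end{remark}

\subsection{A small demonstration}

The mechanism behind Theorem~\ref{t:hole} is visible when $n=2$ and only the entry $\vec f_1^*H\vec f_1$ is observed. Let $X=\{a,b,c\}$ with $a<b<c$. This entry is uniformly distributed between the two eigenvalues of $H$. Its law $\nu_y$, when $y$ is missing, is therefore uniform on $[b,c]$, $[a,c]$ or $[a,b]$ for $y=a,b,c$, respectively. Splitting $[a,c]$ at $b$ gives
\[
\nu_b=\frac{c-b}{c-a}\,\nu_a+\frac{b-a}{c-a}\,\nu_c .
\]
So the probability of every event is an affine function of the missing eigenvalue.

\section{The rank of a procedure}\label{sec:rank}

Our reductions combine a quantum algorithm with exact classical products. We need a measure of cost that covers both and adds under composition.

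\begin{definition}
A complex Borel measure $\nu$ on $\Sym_N$ is \emph{$r$-null} if
\[
\hat\nu(R):=\int e^{i\tr(RW)}\,\nu(\sd W)=0\qquad\text{for all }R\in\Sym_N\text{ of rank at most }r.
\]
A \emph{procedure} is a Markov kernel $W\mapsto P_W$ from $\Sym_N$ to a Euclidean space. It has \emph{rank at most $r$} if $\int P_W(S)\,\nu(\sd W)=0$ for every Borel set $S$ and every $r$-null $\nu$.
\end{definition}

A procedure that ignores $W$ has rank zero.

\begin{definition}
A \emph{query of rank $\rho$} is a family of unitary operators $O_W=\int e^{i\tr(RW)}\,\mathcal E(\sd R)$, where $\mathcal E$ is a projection-valued measure on the matrices in $\Sym_N$ of rank at most $\rho$.
\end{definition}

After a Fourier transform in the second register, the matrix--vector query is multiplication by $e^{-i\vec\xi^TW\vec x}$. It has rank two, with $R=-(\vec\xi\vec x^T+\vec x\vec\xi^T)/2$. In the same way the evaluation query is multiplication by $e^{-i\omega\vec x^TW\vec x}$, and has rank one. Inverting or controlling a query does not increase its rank.

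\begin{lemma}\label{l:rank}
\begin{enumerate}[(a)]
\item The output of an algorithm that makes $t$ queries of rank $\rho$ is a procedure of rank at most $2\rho t$.
\item For fixed $\vec x$, the procedure that outputs $W\vec x$ has rank at most $2$.
\item Let $P$ have rank at most $r$. For fixed $c\in\R$, symmetric $B$ and rectangular $V$, so does $W\mapsto P_{B+cVWV^T}$.
\item Let $P$ have rank at most $r$. Let $P'_{y,W}$ be a kernel, measurable in $(y,W)$, that has rank at most $r'$ for every fixed $y$. Then drawing $y\sim P_W$ and $y'\sim P'_{y,W}$, and outputting $(y,y')$, is a procedure of rank at most $r+r'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $P_W(S)=\langle\Psi_W,\Pi(S)\Psi_W\rangle$, where $\Psi_W$ is the final state and $0\le\Pi(S)\le I$. Suppose first that each measure $\mathcal E$ has finite support. Then $\Psi_W$ is a finite sum of fixed vectors multiplied by $e^{i\tr(RW)}$, with $R$ of rank at most $\rho t$. Hence $P_W(S)$ is a finite linear combination of such exponentials with rank at most $2\rho t$, and the claim follows.

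In general, choose Borel maps $\sigma_j$, each with finitely many values, all of rank at most $\rho$, such that $\sigma_j(R)\to R$ for every $R$ of rank at most $\rho$. The unitary operators $\int e^{i\tr(\sigma_j(R)W)}\mathcal E(\sd R)$ converge strongly to $O_W$ for every $W$. The corresponding probabilities converge pointwise to $P_W(S)$, and dominated convergence applies.

(b) The image of a $2$-null measure $\nu$ under $W\mapsto W\vec x$ has Fourier transform $\vec\xi\mapsto\hat\nu((\vec\xi\vec x^T+\vec x\vec\xi^T)/2)=0$. It is therefore the zero measure.

(c) The image of an $r$-null measure $\nu$ has Fourier transform $e^{i\tr(RB)}\hat\nu(cV^TRV)$, so it is $r$-null.

(d) Let $\nu$ be $(r+r')$-null. Disintegrate with respect to $y$:
\[
P_W(\sd y)\,\nu(\sd W)=\nu_y(\sd W)\,\sigma(\sd y),
\]
where $\sigma$ is a finite positive measure and each $\nu_y$ has total variation at most one. If $R$ has rank at most $r'$, then $e^{i\tr(RW)}\nu(\sd W)$ is $r$-null. So, for every Borel set $S$,
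\[
\int_S\hat\nu_y(R)\,\sigma(\sd y)=\int P_W(S)\,e^{i\tr(RW)}\,\nu(\sd W)=0 .
\]
Thus $\hat\nu_y(R)=0$ for almost every $y$. Using a countable dense set of such $R$ and the continuity of $\hat\nu_y$, we find that almost every $\nu_y$ is $r'$-null. For a Borel set $S$ of pairs $(y,y')$, with sections $S_y$, the integral to be computed is $\iint P'_{y,W}(S_y)\,\nu_y(\sd W)\,\sigma(\sd y)$, and it vanishes.
\end{proof}

\begin{remark}\label{r:digits}
Consider an oracle that accepts finitely many vectors $\vec x$ and writes $W\vec x$, rounded down to a grid, into a discrete register. Prepare an auxiliary register in a state supported in $(0,\varsigma)^N$, apply the matrix--vector query, write the rounded contents, and apply the inverse query. For each fixed $W$ this simulation is exact once $\varsigma$ is small. By dominated convergence, $t$ calls to the discrete oracle have rank at most $8t$. Rounded evaluations are handled in the same way.
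\end{remark}

\section{Orthogonal polynomials on a Chebyshev grid}\label{sec:OPs}

Fix $K\ge3/2$ and an integer $m\ge1$. Put $\theta=\theta(K)$, $s=m\theta$ and
\begin{equation}\label{eq:grid}
z(\lambda)=\frac{K+1-2\lambda}{K-1},\qquad x_j=1+(K-1)\sin^2\frac{j\pi}{2m},\quad 0\le j\le m .
\end{equation}
Then $z(x_j)=\cos(j\pi/m)$, $z(0)=\cosh\theta$ and $\sinh\theta=2\sqrt K/(K-1)$. Since $\theta=2\operatorname{artanh}K^{-1/2}$, monotonicity and evaluation at $K=3/2$ give
\begin{equation}\label{eq:theta}
2\le\theta\sqrt K\le3,\qquad \sinh\theta\le\tfrac94\theta,\qquad \theta(\sqrt K+6)\le17 .
\end{equation}
Let $\delta_0=\delta_m=1/2$, and let $\delta_j=1$ for $0<j<m$.

\subsection{Extrapolation to the origin}

Let $\ell_0,\dots,\ell_m$ be the Lagrange basis for the nodes $x_0,\dots,x_m$.

\begin{lemma}\label{l:extrap}
\begin{enumerate}[(a)]
\item $\sum_j\ell_j(0)=1$ and $\sum_j|\ell_j(0)|=\cosh s$.
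\item If $\deg G\le m$ and $|G(x_j)|\le1$ for all $j$, then for $0\le\lambda\le1$,
\[
|G(\lambda)|\le e^s,\qquad |G(\lambda)-G(0)|\le\tfrac14\lambda se^s .
\]
\item For integers $J\ge1$, $\sum_{j>J}|\ell_j(0)|\le2s^2e^s/J$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\ell_j(\lambda)=\prod_{i\ne j}(x_i-\lambda)/(x_i-x_j)$. So $(-1)^j\ell_j$ is nonnegative and nonincreasing on $(-\infty,1]$. Also $\sum_j\ell_j=1$ and $\sum_j(-1)^j\ell_j(\lambda)=T_m(z(\lambda))$. This proves (a) and the first bound in (b). Since $T_m$ is convex on $[1,\infty)$,
\[
|G(\lambda)-G(0)|\le T_m(z(0))-T_m(z(\lambda))\le\frac{2\lambda}{K-1}\,\frac{m\sinh s}{\sinh\theta}=\frac{\lambda m\sinh s}{\sqrt K}\le\tfrac14\lambda se^s .
\]
The barycentric weights of this grid are proportional to $(-1)^j\delta_j$ \cite{BT04}. Hence $|\ell_j(0)|$ is proportional to $\delta_j/x_j$, and $|\ell_j(0)|\le2|\ell_0(0)|/x_j\le2e^s/x_j$. Finally $x_j\ge(K-1)j^2/m^2\ge j^2/s^2$, by \eqref{eq:theta} and $K-1\ge K/3$. Summing over $j>J$ gives (c).
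\end{proof}

\subsection{Two filters}

The first filter is the MINRES residual polynomial for the arcsine law. The formula for it, and for its norm, is the one in \cite[Section 4.2]{PT20}.

\begin{lemma}\label{l:minres}
For $0\le k<m$ there is a real polynomial $\varphi$ of degree at most $k$ with $\varphi(0)=1$ and
\[
\sum_{j=0}^m\varphi(x_j)^2\le\frac{9s}{\sinh((2k+1)\theta)} .
\]
\end{lemma}

\begin{proof}
Let $\varrho$ be the arcsine law on $[1,K]$. The polynomials $p_0=1$ and $p_a(\lambda)=\sqrt2\,T_a(z(\lambda))$, $a\ge1$, are orthonormal for $\varrho$. Set
\[
\varphi(\lambda)=\frac{\sum_{a=0}^kp_a(0)p_a(\lambda)}{\sum_{a=0}^kp_a(0)^2},\qquad\text{so that}\qquad\int\varphi^2\,\sd\varrho=\frac1{\sum_{a=0}^kp_a(0)^2}.
\]
The denominator satisfies
\[
\sum_{a=0}^kp_a(0)^2=1+\sum_{a=1}^k\big(1+\cosh 2a\theta\big)\ge\frac{\sinh((2k+1)\theta)}{2\sinh\theta}.
\]
The quadrature rule with nodes $x_j$ and weights $\delta_j/m$ is exact for $\varrho$ in degrees below $2m$. Therefore $\sum_j\varphi(x_j)^2\le2m\int\varphi^2\,\sd\varrho$. Now use $4m\sinh\theta\le9s$.
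\end{proof}

\begin{lemma}\label{l:post}
There is a real polynomial $\psi$ of degree $k'=\lceil\sqrt K/2\rceil$ with $\psi(0)=1$ and $\lambda\psi(\lambda)^2\le1$ on $[0,K]$.
\end{lemma}

\begin{proof}
Define $\psi(K\sin^2\alpha)=\sin((2k'+1)\alpha)/((2k'+1)\sin\alpha)$. Then $\lambda\psi(\lambda)^2\le K/(2k'+1)^2$.
\end{proof}

\section{Invariant ensembles with a missing eigenvalue}\label{sec:hole}

For a partition $\mu$, let $\operatorname{len}(\mu)$ be its number of parts and $s_\mu$ its Schur polynomial. We write $s_\mu(M)$ for its value at the eigenvalues of a matrix $M$. We use four classical facts; see \cite[Chapter I]{Mac95}.
\begin{enumerate}[(i)]
\item For an $n\times n$ matrix $M$, $(\tr M)^k=\sum f^\mu s_\mu(M)$. The sum is over partitions of $k$ with at most $n$ parts, and $f^\mu$ counts standard tableaux.
\item If $\operatorname{len}(\mu)\le n$, then $s_\mu$ is the character of an irreducible polynomial representation of $\mathrm{GL}_n(\C)$. By Schur's lemma,
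\[
\int_{\mathrm U(n)}s_\mu(RUMU^*)\,\sd U=\frac{s_\mu(R)s_\mu(M)}{s_\mu(I_n)} .
\]
\item $s_\mu$ vanishes if fewer than $\operatorname{len}(\mu)$ of its arguments are nonzero.
\item $s_\mu(X)=\det[h_{\mu_a-a+b}(X)]_{a,b=1}^{\operatorname{len}(\mu)}$, where $\sum_jh_j(X)u^j=\prod_{x\in X}(1-xu)^{-1}$ and $h_j=0$ for $j<0$.
\end{enumerate}

\begin{lemma}\label{l:moments}
Let $X$ be a multiset of $n+1$ real numbers, and let $R$ be an $n\times n$ Hermitian matrix of rank at most $r$. For every integer $k\ge0$, the function $y\mapsto\Exp(\tr RH_{X\setminus y})^k$ on $X$ is the restriction of a polynomial of degree at most $r$.
\end{lemma}

\begin{proof}
By (i)--(iii),
\[
\Exp(\tr RH_{X\setminus y})^k=\sum_{\operatorname{len}(\mu)\le\min\{r,n\}}\frac{f^\mu s_\mu(R)}{s_\mu(I_n)}\,s_\mu(X\setminus y),
\]
where $\mu$ runs over partitions of $k$. Deleting $y$ multiplies the generating function in (iv) by $1-yu$. Thus
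\[
h_j(X\setminus y)=h_j(X)-y\,h_{j-1}(X).
\]
So $s_\mu(X\setminus y)$ is a determinant of order at most $r$ whose entries are affine in $y$.
\end{proof}

\begin{proposition}\label{p:hole}
Let $P$ be a procedure on $\Sym_{2n}$ of rank at most $r$, let $S$ be a Borel set, and let $X$ be a multiset of $n+1$ real numbers. There is a real polynomial $p$ of degree at most $r$ such that
\[
\Exp P_{\iota(H_{X\setminus y})}(S)=p(y)\qquad\text{for all }y\in X.
\]
\end{proposition}

\begin{proof}
Let $y$ run over the distinct elements of $X$. Take real numbers $\alpha_y$ with $\sum_y\alpha_yy^j=0$ for $0\le j\le r$. Let $\nu=\sum_y\alpha_y\nu_y$, where $\nu_y$ is the law of $\iota(H_{X\setminus y})$. We claim that $\nu$ is $r$-null.

A matrix $R\in\Sym_{2n}$ of rank at most $r$ can be written as $\sum_{a=1}^rc_a\vec x_a\vec x_a^T$. Regard the $\vec x_a$ as vectors in $\C^n$, and put $R'=\sum_ac_a\vec x_a\vec x_a^*$. Then $R'$ is Hermitian of rank at most $r$, and $\tr(R\,\iota(H))=\tr(R'H)$. By Lemma~\ref{l:moments}, $\int(\tr RW)^k\,\nu(\sd W)=0$ for all $k$. Since $\nu$ has compact support, summing the exponential series gives $\hat\nu(R)=0$.

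It follows that $\sum_y\alpha_y\Exp P_{\iota(H_{X\setminus y})}(S)=0$. A vector that is orthogonal to all such $(\alpha_y)$ lies in the span of the vectors $(y^j)_y$, $0\le j\le r$.
\end{proof}

Theorem~\ref{t:hole} follows from Proposition~\ref{p:hole} and Lemma~\ref{l:rank}(a).

\section{Analysis of the algorithms}\label{sec:analysis}

\subsection{Upper bounds}\label{sec:upper}

Given a bound on $\|W\|$, one query of either type yields $W\vec x$ to any prescribed accuracy, with probability as close to one as we like. For the matrix--vector query, use narrow wave packets in both registers. For the evaluation query this is Jordan's method \cite{Jor05}. Place the first register in a smooth packet of width $\varsigma$ about $\vec x$, and the second in a state with momentum sharply concentrated at $\omega=\varsigma^{-3/2}$. At $\vec x+\vec w$ the query produces the phase
\[
-\omega\big(\vec x^TW\vec x+2\vec w^TW\vec x+\vec w^TW\vec w\big).
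\]
The last term contributes an amount of order $\varsigma^{1/2}$. Measuring the momentum of the first register and dividing by $-2\omega$ therefore gives $W\vec x$, with an error that tends to zero in probability as $\varsigma\to0$.

Hence $N$ queries determine $W$ to any accuracy. Likewise, $k$ queries determine $\pi(W)\vec b$ to any accuracy for all polynomials $\pi$ in a fixed finite family of degree at most $k$.

For linear systems, let $\pi$ be the Chebyshev polynomial of degree $k$ for $[1,\kappa^d]$, normalized by $\pi(0)=1$. The vector $\hat{\vec x}=W^{-1}(I-\pi(W^d))\vec b$ is a polynomial in $W$ applied to $\vec b$, and costs at most $dk$ products. Its error is $\pi(W^d)W^{-1}\vec b$, and $\|\pi(W^d)\|\le2e^{-k\theta(\kappa^d)}$. So $k=\lfloor\log(2/\epsilon)/\theta(\kappa^d)\rfloor+1$ meets each of our error criteria with strict inequality. This gives the upper bounds in Theorems~\ref{t:pd} and~\ref{t:indef}.

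For the largest eigenvalue $\lambda_1$, take a standard Gaussian vector $\vec g$ and $k=\lceil C\epsilon^{-1/2}\log N\rceil$, with $C$ a large absolute constant. Let $a$ run over the positive multiples of $\epsilon/2$ below $2$. If $\lambda_1\le a$, then $\|T_k(W/a)\vec g\|\le\|\vec g\|$. With probability at least $0.9$, the component of $\vec g$ along a top eigenvector is at least an absolute constant times $N^{-1/2}\|\vec g\|$. In that case $\|T_k(W/a)\vec g\|\ge2\|\vec g\|$ whenever $\lambda_1\ge a+\epsilon/2$. The smallest $a$ for which the computed norm is below $\frac32\|\vec g\|$ is then within $\epsilon$ of $\lambda_1$.

\subsection{Proofs for linear systems}

\subsubsection{Non-asymptotic calculations}

\begin{proposition}\label{p:main}
Let $d\in\{1,2\}$, $K\ge3/2$, $0<\tau\le1/10$ and $0<\epsilon\le1/5$. Let $m\ge1$ be an integer, and put $\theta=\theta(K)$ and $s=m\theta$. Assume that
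\begin{equation}\label{eq:cond}
K^{1/d}+\tau\le(1-\tau)\kappa,\qquad N\ge2d(m+1)+2,\qquad 5\epsilon^2se^s+5(d-1)\epsilon e^s\le1 .
\end{equation}
If a procedure of rank at most $r$ on $\Sym_N$ is a $(d,\kappa,\epsilon)$-solver with probability at least $1/2$, then
\begin{equation}\label{eq:main}
r\theta\ge d\Big[s-\log\Big(1+\frac{14400\,s}{\tau^2}\Big)-17\Big].
\end{equation}
\end{proposition}

\begin{proof}
Let $k=\lceil(2\theta)^{-1}\log(1+14400s/\tau^2)\rceil$ and $k'=\lceil\sqrt K/2\rceil$. By \eqref{eq:theta},
\[
2(k+k'+1)\theta\le\log(1+14400s/\tau^2)+17 .
\]
It therefore suffices to derive a contradiction from the assumption
\begin{equation}\label{eq:contra}
r+2d(k+k'+1)\le dm .
\end{equation}
This assumption gives $k<m$, so Lemmas~\ref{l:minres} and~\ref{l:post} provide $\varphi$ and $\psi$. With the grid \eqref{eq:grid}, set
\[
Y=\{\lambda\in\R:\lambda^d\in\{x_0,\dots,x_m\}\},\qquad\eta=(17\epsilon^2)^{1/d}<1,\qquad X=Y\cup\{0,\eta\}.
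\]
Then $X$ has $n+1$ elements, where $n=d(m+1)+1\le N/2$. Since $\sinh u\ge(e^u-1)/2$, the choice of $k$ gives
\begin{equation}\label{eq:small}
\sum_{\lambda\in Y}\varphi(\lambda^d)^2\le\frac{18s}{\sinh((2k+1)\theta)}\le\frac{\tau^2}{400}.
\end{equation}

Consider the following test for the singularity of an $n\times n$ Hermitian matrix $H$.

\medskip
\noindent\fbox{\parbox{0.96\textwidth}{
\textbf{Algorithm 1: Singularity test}
\begin{enumerate}
\item Draw a standard complex Gaussian vector $\vec g\in\C^n$ and compute $\vec v=\varphi(H^d)\vec g$. Reject if $\vec v=0$. Otherwise set $\vec b=\vec v/\|\vec v\|$.
\item Apply the solver to $(H+\vec b\vec b^*)\vec x=\vec b$, obtaining $\hat{\vec x}$.
\item Compute $\vec w=\psi(H^d)\hat{\vec x}$.
\item Accept if and only if $\vec w^*H^d\vec w<17\epsilon^2\|\vec w\|^2$.
\end{enumerate}}}
\medskip

In detail, step (2) runs the solver on
\[
W=V_{\vec b}\big[(1-\tau)^{-1}\iota(H+\vec b\vec b^*)\oplus I_{N-2n}\big]V_{\vec b}^T,
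\]
where $V_{\vec b}$ is an orthogonal matrix, measurable in $\vec b$, that takes $(\vec b,0)$ to $\vec f_1$. We multiply the answer by $(1-\tau)^{-1}V_{\vec b}^T$ and keep the first $2n$ coordinates. All steps make sense with any element of $\Sym_{2n}$ in place of $\iota(H)$.

Steps (1), (3) and (4) use at most $d(k+k'+1)$ classical products. By Lemma~\ref{l:rank}(b)--(d) and \eqref{eq:contra}, the test has rank at most $dm$. By Proposition~\ref{p:hole}, it accepts $H_{X\setminus y}$ with probability $p(y)$, where $\deg p\le dm$. We examine the three kinds of $y$.

\emph{The eigenvalue $0$ is missing.} All eigenvalues of $H^d$ are at least $17\epsilon^2$, so the test never accepts. Thus $p(0)=0$.

\emph{The eigenvalue $\eta$ is missing.} Now $H$ has a unit null vector $\vec u$, and its other eigenvalues are the points of $Y$. Given $H$, the weights that $\vec g$ places on the eigenvectors are independent exponential variables of mean one. Since $\varphi(0)=1$, we have $|\vec u^*\vec v|^2\ge1/20$ with probability at least $0.95$. By \eqref{eq:small} and Markov's inequality, $\|\vec v-\vec u\vec u^*\vec v\|^2\le\tau^2/20$ with probability at least $0.95$. When both events occur, the sine of the angle between $\vec b$ and $\vec u$ is at most $\tau$, that is,
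\[
\|\vec b\vec b^*-\vec u\vec u^*\|\le\tau .
\]
The spectrum of $H+\vec u\vec u^*$ is contained in $Y\cup\{1\}$. Weyl's inequality and \eqref{eq:cond} then place the spectrum of $W$ in $E_d(\kappa)$. So, with conditional probability at least $1/2$, the error $\vec e=\hat{\vec x}-\vec x$ satisfies $\|\vec e\|\le\epsilon/(1-\tau)\le2\epsilon$.

The exact solution is $\vec x=\vec u/(\vec b^*\vec u)$, so $H\vec x=0$ and $|\vec u^*\vec x|\ge1$. Consequently
\[
\vec w^*H^d\vec w=\vec e^*H^d\psi(H^d)^2\vec e\le4\epsilon^2,\qquad\|\vec w\|\ge|\vec u^*\vec w|=|\vec u^*\hat{\vec x}|\ge1-2\epsilon\ge\tfrac12,
\]
and the test accepts. Thus $p(\eta)\ge0.9\cdot\frac12=0.45$.

\emph{A point of $Y$ is missing.} Here we use only that $0\le p(y)\le1$.

The polynomial $G=2p-1$ therefore satisfies $|G|\le1$ on $Y$ and $G(\eta)-G(0)\ge0.9$. If $d=1$, Lemma~\ref{l:extrap}(b) gives
\[
G(\eta)-G(0)\le\tfrac{17}4\epsilon^2se^s .
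\]
If $d=2$, write $G(\lambda)=G_0(\lambda^2)+\lambda G_1(\lambda^2)$. Both $G_0$ and $G_1$ have degree at most $m$. Both are bounded by one at each $x_j$, because $|G(\pm\sqrt{x_j})|\le1$ and $x_j\ge1$. The same lemma gives
\[
G(\eta)-G(0)\le\tfrac{17}4\epsilon^2se^s+\sqrt{17}\,\epsilon e^s .
\]
In either case \eqref{eq:cond} bounds the right-hand side by $0.85$, which is a contradiction.
\end{proof}

\subsubsection{Asymptotic calculations}

\begin{proposition}\label{p:order}
There are absolute constants $c,\epsilon_0,N_0>0$ with the following property. Let $d\in\{1,2\}$, $N\ge N_0$, $\kappa\ge2$ and $\epsilon\le\epsilon_0$. If a procedure of rank at most $r$ is a $(d,\kappa,\epsilon)$-solver with probability at least $1/2$, then
\[
r\ge c\min\{N,\kappa^{d/2}\log(1/\epsilon)\}.
\]
\end{proposition}

\begin{proof}
Take $\tau=1/10$ and $L=\log(1/\epsilon)$. Choose an absolute constant $s_0\ge1$ such that the bracket in \eqref{eq:main} is at least $s/2$ for $s\ge s_0$. Put
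\[
K_*=(0.9\kappa-0.1)^d,\qquad m=\Big\lfloor\min\Big\{\frac{N-6}4,\frac L{2\theta(K_*)}\Big\}\Big\rfloor .
\]
Note that $K_*\ge(0.85\kappa)^d>3/2$. For suitable $N_0$ and $\epsilon_0$ we have $m\ge s_0$ and $L\ge2s_0$, and the last condition in \eqref{eq:cond} holds for all $s\le L/2$.

If $m\theta(K_*)\ge s_0$, take $K=K_*$. Otherwise take $K\in[3/2,K_*]$ with $m\theta(K)=s_0$, which is possible because $m\theta(3/2)\ge s_0$. In both cases $s_0\le s\le L/2$, and \eqref{eq:cond} holds. Proposition~\ref{p:main} gives $r\ge m/2$. Finally, $1/\theta(K_*)\ge\sqrt{K_*}/3$ by \eqref{eq:theta}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{t:pd}(a) and \ref{t:indef}]
For $N\ge N_0$, combine Proposition~\ref{p:order} with Lemma~\ref{l:rank}(a). For $N<N_0$ it is enough that one query is needed, and this follows by comparing $W=I$ with $W=2I$. The upper bounds are in Section~\ref{sec:upper}.
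\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:pd}(b)]
We may assume $L\ge10$. Take $d=1$ and
\[
\tau=\frac1L,\qquad K=(1-\tau)\kappa-\tau,\qquad m=\Big\lfloor\frac{2L-\log(10L)}{\theta(K)}\Big\rfloor .
\]
Then $K\ge3/2$ and $5\epsilon^2se^s\le1$. Since $\theta(K)\ge\theta(\kappa)$, we also have $2m+4\le4k_*+4\le N$. So \eqref{eq:cond} holds. As $s=2L-O(\log L)$, Proposition~\ref{p:main} gives
\[
r\,\theta(K)\ge2L-O(\log L).
\]
On $[3/2,\infty)$ the derivative of $\log\theta(K)$ with respect to $\log K$ is at most $3/2$ in absolute value. Moreover $K/\kappa\ge1-3\tau/2$. Hence $\theta(K)=(1+O(1/L))\theta(\kappa)$, uniformly in $\kappa\ge2$, and
\[
r\ge\big(2-O(L^{-1}\log L)\big)k_* .
\]
By Lemma~\ref{l:rank}(a) we may take $r=2t$ for evaluation queries and $r=4t$ for matrix--vector queries. The upper bound from Section~\ref{sec:upper} is $(1+O(1/L))k_*$.
\end{proof}

\subsection{Proof for the largest eigenvalue}

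With one missing eigenvalue the argument would give only $\epsilon^{-1/2}$. To gain the factor $\log N$, we hide the missing eigenvalue among many others.

\begin{proof}[Proof of Theorem~\ref{t:eig}]
The upper bound is in Section~\ref{sec:upper}. At least one query is always needed, so we may assume that $N$ exceeds an absolute constant. Put
\[
K=\frac1{3\epsilon},\qquad m=\Big\lfloor\min\Big\{\frac N4,\frac{\log N}{10\,\theta(K)}\Big\}\Big\rfloor,\qquad M=\lfloor N^{1/3}\rfloor,\qquad J=\min\{M,m\}.
\]
By \eqref{eq:theta}, $m\asymp\min\{N,\epsilon^{-1/2}\log N\}$. By Lemma~\ref{l:rank}(a), it suffices to rule out an estimator of rank at most $m$.

Let $X$ consist of $0$, of $M$ copies of each of $x_0,\dots,x_J$, and of one copy of each $x_j$ with $j>J$. Deleting $M$ elements leaves $n\le M^2+m+1\le N/2$ elements. For an $n\times n$ Hermitian matrix $H$, apply the estimator to $\iota(I-H/K)\oplus0_{N-2n}$, and accept if the estimate exceeds $1-3\epsilon/2$. This test has rank at most $m$.

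Let $\Phi(y_1,\dots,y_M)$ be its acceptance probability on $H_{X\setminus y_1\setminus\dots\setminus y_M}$. The function $\Phi$ is symmetric. If $0$ is deleted, the largest eigenvalue is at most $1-3\epsilon$, so $\Phi\le1/3$. If $0$ is not deleted, the largest eigenvalue is $1$, so $\Phi\ge2/3$.

Fix $y_2,\dots,y_M\in\{x_0,\dots,x_J\}$. After these are deleted, $X$ still contains $0$ and every $x_j$. Proposition~\ref{p:hole} and Lagrange interpolation give
\begin{equation}\label{eq:interp}
\Phi(0,y_2,\dots,y_M)=\sum_{j=0}^m\ell_j(0)\,\Phi(x_j,y_2,\dots,y_M).
\end{equation}
Set
\[
\Lambda=\sum_{j\le J}|\ell_j(0)|\le e^s,\qquad\zeta=\sum_{j>J}|\ell_j(0)| .
\]
Let $y_1,\dots,y_M$ be independent, each equal to $x_j$ with probability $|\ell_j(0)|/\Lambda$ for $j\le J$. Define $\chi(x_j)=\Lambda\operatorname{sign}\ell_j(0)$ and $\bar\chi=M^{-1}\sum_i\chi(y_i)$. By Lemma~\ref{l:extrap}(a),
\[
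\Exp\bar\chi=\sum_{j\le J}\ell_j(0)\ge1-\zeta,\qquad\Exp|\bar\chi-\Exp\bar\chi|\le\frac{\Lambda}{\sqrt M}.
\]
If $J=m$, then $\zeta=0$. Otherwise $\zeta\le2s^2e^s/M$ by Lemma~\ref{l:extrap}(c). Since $s\le\frac1{10}\log N$, both $\zeta$ and $\Lambda/\sqrt M$ tend to zero as $N\to\infty$, uniformly in $\epsilon$.

Now average \eqref{eq:interp} over $y_2,\dots,y_M$. The terms with $j\le J$ contribute $\Exp[\chi(y_1)\Phi(y_1,\dots,y_M)]$, which equals $\Exp[\bar\chi\,\Phi(y_1,\dots,y_M)]$ by symmetry. The other terms contribute at least $-\zeta$. For large $N$ we obtain
\[
\frac13\ge\Exp[\bar\chi\,\Phi]-\zeta\ge\frac23(1-\zeta)-\frac\Lambda{\sqrt M}-\zeta>\frac13,
\]
a contradiction.
\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{c:convex}]
For $W$ with spectrum in $[1,\kappa]$, let
\[
F(\vec x)=\frac\beta\kappa\Big(\frac12\vec x^TW\vec x-D\vec f_1^T\vec x\Big),
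\]
with $D=1$ in part (a). Its minimizer $\vec x_*=DW^{-1}\vec f_1$ has norm at most $D$, and
\[
F(\hat{\vec x})-\min F=\frac\beta{2\kappa}\|\hat{\vec x}-\vec x_*\|_W^2 .
\]
After a Fourier transform, a joint query to $F$ and $\nabla F$ is multiplication by $\exp(-i(\beta/\kappa)(\vec\xi+\omega\vec x/2)^TW\vec x)$, times a phase that does not depend on $W$. So it is a query of rank two.

In (a), the output has relative error at most $\epsilon$ in the $W$-norm. In (b), take $\kappa=\epsilon_0^2\beta D^2/(2\delta)\ge2$, so that $\|\hat{\vec x}/D-W^{-1}\vec f_1\|\le\epsilon_0$. Proposition~\ref{p:order} applies in both cases. For $N<N_0$, it suffices as before that one query is needed.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:games}]
Let $N$ be the largest integer with $6\delta N^{3/2}\sqrt{\log N}\le\epsilon_0$. Let $W$ have spectrum in $E_2(N)$. Draw a Haar orthogonal matrix $O$, put $\gamma=(3\sqrt{N\log N})^{-1}$, and define
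\[
B=\gamma\,[\,OW,\ -OW\,]-\gamma N^{-1/2}O\vec f_1\vec 1^T,\qquad A=\frac12\begin{bmatrix}B\\-B\end{bmatrix},
\]
where $\vec 1\in\R^{2N}$ is the vector of ones. The columns of $W$ have norm at most $N$. By concentration on the sphere, each entry of $\gamma OW$ exceeds one in absolute value with probability at most $2N^{-9/2}$. So $A\in[-1,1]^{2N\times2N}$ with probability tending to one.

For a probability vector $\vec u=(\vec u^+,\vec u^-)\in\R^{2N}$, put $\vec x(\vec u)=\sqrt N(\vec u^+-\vec u^-)$. The best response to $\vec u$ has payoff
\[
\tfrac12\|B\vec u\|_\infty=\tfrac12\gamma N^{-1/2}\big\|O(W\vec x(\vec u)-\vec f_1)\big\|_\infty .
\]
The vector $W^{-1}\vec f_1$ has $\ell_1$-norm at most $\sqrt N$, so it equals $\vec x(\vec u)$ for some $\vec u$. The game therefore has value zero. If $\vec u$ belongs to a pair of strategies with duality gap at most $\delta$, then
\[
\|W\vec x(\vec u)-\vec f_1\|\le2\delta N/\gamma\le\epsilon_0 .
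\]
For fixed $O$, the form $\vec\xi^TA\vec u$ equals $\tilde{\vec\xi}^TW\tilde{\vec u}$ plus a term independent of $W$, where $\tilde{\vec\xi}$ and $\tilde{\vec u}$ are linear in $\vec\xi$ and $\vec u$. So a query to $A$ or $A^T$ is a query of rank two to $W$, up to a known phase. A $t$-query algorithm for the game thus gives a $(2,N,\epsilon_0)$-solver of rank at most $4t$, which succeeds with probability at least $1/2$ when $\delta$ is small. Proposition~\ref{p:order} gives $t=\Omega(N)$.
\end{proof}

\end{document}
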